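\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}} \def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\KK{{\mathbb K}} \def\LL{{\mathbb L}} \def\KZ{\mathbb{KZ}}
\def\Pbold{\mathbf P} \def\Ubold{\mathbf U} \def\Vbold{\mathbf V}
\def\Ecal{{\mathcal E}} \def\Fcal{{\mathcal F}} \def\Gcal{{\mathcal G}}
\def\Hcal{{\mathcal H}} \def\Jcal{{\mathcal J}} \def\Ncal{{\mathcal N}}
\def\Ocal{{\mathcal O}} \def\Rcal{{\mathcal R}} \def\Wcal{{\mathcal W}}
\def\glie{{\mathfrak g}} \def\nlie{{\mathfrak n}}
\def\half{{\tfrac12}} \def\ii{{\mathrm i}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

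\title{The mixed Hodge structure of the KZ system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32G34; Secondary 14D07, 17B37}
\keywords{KZ system, mixed Hodge structure, quantum group, Jantzen filtration}

\begin{document}

\begin{abstract}
By a theorem of Looijenga, a KZ system with rational parameter underlies a variation of mixed Hodge structure. We determine its two filtrations, for every simple Lie algebra and all dominant weights. The weight filtration is dual to a Jantzen filtration for Lusztig's quantum group. The Hodge filtration is the Harder-Narasimhan filtration of an explicit vector bundle on the projective line of the parameter. We deduce the description of the weights by the Andersen filtration predicted by Belkale and Fakhruddin, and the conjecture of Belkale, Fakhruddin and Mukhopadhyay that relates both filtrations to conformal blocks.
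\end{abstract}

\maketitle

\section*{Introduction}
Consider the KZ system of a simple Lie algebra $\glie$, with dominant weights $\lambda_1,\dots,\lambda_n$ at points of the affine line, a dominant weight $\nu$ at infinity, and a rational parameter $\kappa$. Building on work of Schechtman-Varchenko \cite{sv}, Looijenga \cite[Theorem 3.7]{loo} identified it with the image of a map between two cohomology groups with supports. (He takes $\nu=0$. His proof was completed in \cite{bbm} and extended to all $\nu$ in \cite{bfm}.) The system thus becomes a variation of mixed Hodge structure, and he asked how its weight filtration can be read off from the KZ data \cite[Remark 3.8]{loo}.

We answer this question and also find the Hodge filtration. We take $\kappa>0$, since a change of sign amounts to Poincar\'e duality, and impose no other condition. Theorem \ref{thm:weight} says that integration over explicit real cycles makes the KZ system dual to a space of highest weight vectors in a tensor product of dual Weyl modules for Lusztig's quantum group. The weights are, up to an explicit shift, the orders of the zeros and poles of the contravariant form on that space. Roots of unity of small order are allowed. Theorem \ref{thm:hodge} says that the Hodge filtration is the filtration by degree on certain rational functions of $h=1/\kappa$. These functions are singled out by the behavior of the $L^2$ pairing at the smaller values of $h$.

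The closest earlier results are as follows. Belkale, Fakhruddin and Mukhopadhyay \cite{bfm} gave an algorithm for the ranks of the Hodge filtration in type $A$. At integral level they conjectured that the conformal blocks are exactly the part of lowest weight, and that the Hodge filtration is bounded by the conformal blocks of higher level. They also predicted purity of weight zero for integral $1/\kappa$ and proved this in type $A$. Belkale and Fakhruddin \cite[\S1.2]{bf} then conjectured that the weight filtration is dual to Andersen's filtration when the Weyl modules of the $\lambda_i$ are simple. They verified the resulting value for the sum of the weights in type $A$ and obtained bounds on the weights in special cases. The idea that quantum groups govern the weights is theirs. The three predictions are the subject of Corollaries \ref{cor:wzw}, \ref{cor:zero} and \ref{cor:andersen} respectively, each for all $\glie$.

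Two qualifications are needed. In \cite{bf} the KZ system is matched with the quantum group by the Kazhdan-Lusztig equivalence \cite{kl}. We use the period isomorphism of Theorem \ref{thm:weight} in its place and do not compare the two. For Weyl modules that are not simple, \cite{bf} proposes a description by a spectral sequence. Our theorem covers these modules, but its answer has a different form, and we do not discuss that proposal.

Our method is to treat the exponent $h$ as a variable, and it borrows from several sources. That weight filtrations should be Jantzen filtrations is the theme of Beilinson-Bernstein \cite{bb}. We obtain such a statement from Deligne's fiber functor for perverse sheaves on $\CC^\times$ \cite{katz}. Sabbah and Yu \cite{sy} describe the irregular Hodge filtration of $e^{f}$ by a Harder-Narasimhan filtration, and Proposition \ref{prop:bundle} is an analogue for $f^h$. The dictionary between twisted cycles and quantum groups goes back to Schechtman and Varchenko (see \cite{var}) and was developed in \cite{bfs,ks}. Divided powers appear in this context in \cite{gai,cf}, under restrictions on the root of unity. We avoid such restrictions by working with the dual of the divided power algebra, which is generated by root vectors.

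Section \ref{sect:shuffle} places the relevant modules in a quantum shuffle algebra. Section \ref{sect:exponent} contains the Hodge theory. The two main theorems are stated and proved in Section \ref{sect:main}, except for an integrality property of real cycles, which is left to an appendix. Section \ref{sect:appl} gives the applications.

\medskip
\textit{Conventions.}
The simple roots are $\alpha_1,\dots,\alpha_r$, long roots have square length $2$, and $\rho$ is half the sum of the positive roots. We assume $n\ge2$ and $\sum_i\lambda_i-\nu=\sum_k m_k\alpha_k$ with $m_k\in\ZZ_{\ge0}$, and put $M=\sum_k m_k$.

For a real number $b>0$, let $\Lambda$ be the ring of germs at $b$ of holomorphic functions of $h$. Put $s=h-b$ and $\KK=\Lambda[1/s]$. A \emph{unit} is a unit of $\Lambda$. In statements about Hodge structures, $b=1/\kappa$ is rational. We write $q^x=\exp(\pi\ii hx)\in\Lambda$, $q_k=q^{(\alpha_k,\alpha_k)/2}$ and $[j]_k=(q_k^j-q_k^{-j})/(q_k-q_k^{-1})$. Finally,
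\[
\varepsilon=\prod_k(q_k-q_k^{-1})^{m_k},\qquad
M_0=\operatorname{ord}_s\varepsilon=\sum_{k:\ b(\alpha_k,\alpha_k)/2\in\ZZ}m_k .
\]

\section{Tensor products in a quantum shuffle algebra}\label{sect:shuffle}

\subsection*{A Jantzen filtration}
Let $\Ubold$ be the quantized enveloping algebra of $\glie$ over $\KK$. On a vector of weight $\mu$, $[E_k,F_l]$ acts as $\delta_{kl}[\mu(\check\alpha_k)]_k$. We write $|x|$ for the weight of $x$ and let $T=E_k$ or $F_k$ act on tensor products by
\begin{equation}\label{eq:coprod}
T(x\otimes y)=q^{-(\alpha_k,|y|)/2}\,Tx\otimes y+q^{(\alpha_k,|x|)/2}\,x\otimes Ty .
\end{equation}
This is the coproduct of \cite{lus} after the generators are multiplied by $K_k^{\pm1/2}$. Let $\Ubold^-_\Lambda$ be the $\Lambda$-algebra generated by the divided powers $F_k^j/[j]_k!$.

The simple module $\Vbold_i$ with highest vector $v_i$ of weight $\lambda_i$ has a symmetric form with $\langle v_i,v_i\rangle=1$ for which $E_k$ and $F_k$ are adjoint. It contains the Weyl module $\Delta_i=\Ubold^-_\Lambda v_i$ and the dual lattice $\nabla_i$. Let $\Vbold$, $\Delta$ and $\nabla$ be the tensor products over $i=1,\dots,n$. By \eqref{eq:coprod}, $E_k$ and $F_k$ are adjoint for the product form on $\Vbold$.

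Let $S_\KK\subset\Vbold$ be the space of vectors of weight $\nu$ killed by all $E_k$, and put $S=S_\KK\cap\nabla$. As $\Vbold$ is semisimple, its $\nu$-weight space is the orthogonal direct sum of $S_\KK$ and $(\sum_kF_k\Vbold)_\nu$. As $S$ is saturated in $\nabla_\nu$, the orthogonal projection maps $\Delta_\nu$ onto the lattice $S^\#\subset S_\KK$ dual to $S$.

Tensor products of Weyl modules have Weyl filtrations \cite[Ch.~27]{lus}. Hence
\[
\bar S:=S/sS=\Hom\big(\Delta(\nu),\nabla(\lambda_1)\otimes\cdots\otimes\nabla(\lambda_n)\big),
\]
where the right side refers to the Weyl and dual Weyl modules of Lusztig's quantum group at $h=b$. The \emph{Jantzen filtration} of $\bar S$ is
\[
J^j=\text{the image in $\bar S$ of }\{x\in S:\langle x,S\rangle\subset s^j\Lambda\}\qquad(j\in\ZZ).
\]
The form can have poles on $S$, so negative indices matter.

\subsection*{Words}
Take an alphabet with letters $k=1,\dots,r$ of weight $-\alpha_k$ and \emph{stars} $\star_1,\dots,\star_n$ of weights $\lambda_1,\dots,\lambda_n$. Let $\Fcal$ be the $\KK$-span of all words. For words $u,u'$ put
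\[
u*u'=\sum_{\text{shuffles }w}q^{e(w)}w,\qquad e(w)=\half\sum_{x\in u,\ y\in u'}\pm(|x|,|y|),
\]
with the plus sign when $x$ stands to the right of $y$ in $w$. Up to a unit that depends only on the weights, this associative product is the quantum shuffle product of Rosso and Green (see \cite{lec}).

Let $E_k$ delete the last letter of a word if that letter is $k$, and kill the word otherwise. Put
\begin{equation}\label{eq:F}
F_kw=\frac{q^{(\alpha_k,|w|)/2}\,w*k-q^{-(\alpha_k,|w|)/2}\,k*w}{q_k-q_k^{-1}}
=\sum_{w=w'w''}\big[\,|w'|(\check\alpha_k)\big]_k\,w'kw''.
\end{equation}
These are $q$-analogues of the operators in \cite[\S2]{loo}. Both obey \eqref{eq:coprod} with $*$ in place of $\otimes$. For $E_k$, distinguish which factor supplies the last letter. For $F_k$, use the first expression in \eqref{eq:F}.

Define $\iota_i:\Vbold_i\to\Fcal$ by
\[
\iota_i(x)=\sum\langle v_i,E_{k_1}\cdots E_{k_j}x\rangle\ {\star_i}\,k_1\cdots k_j .
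\]
This map commutes with the $E_k$. Moving $F_k$ to the left through $E_{k_1}\cdots E_{k_j}$ shows that it also commutes with the $F_k$. Call a word \emph{standard} if it contains each star once, in the order $\star_1,\dots,\star_n$, and let $u\mapsto u^\circ$ discard all other words. Then
\[
\iota(x_1\otimes\cdots\otimes x_n)=(\iota_1x_1*\cdots*\iota_nx_n)^\circ
\]
commutes with the $E_k$ and the $F_k$. All words in $\iota(x)$ begin with $\star_1$. If $x\in S_\KK$, they also end with $\star_n$.

\subsection*{Integral structures}
Let $[w]!$ be the product of the $[j]_k!$ over the maximal runs $k^j$ in $w$. An element of $\Fcal$ is \emph{integral} if each $w$ occurs in it with coefficient in $[w]!\,\Lambda$.

\begin{lemma}\label{lemma:integral}
A vector $x\in\Vbold$ lies in $\nabla$ if and only if $\iota(x)$ is integral. In particular, $\iota$ is injective.
\end{lemma}
\begin{proof}
For a single factor this is the definition of $\nabla_i$. Integral elements are closed under $*$: the ways of dividing a run $k^j$ into $a$ letters from one factor and $j-a$ from the other contribute a unit times $[j]_k!/([a]_k![j-a]_k!)$. So $\iota(\nabla)$ is integral.

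For the converse, grade $\Vbold$ by $(d_1,\dots,d_n)$, where $d_i$ is the height of $\sum_{j\ge i}(\lambda_j-|x_j|)$. For a component of this degree, every word of its image has at least $d_i$ ordinary letters after $\star_i$. Equality holds for all $i$ only for the plain concatenations, and these occur with unit factors. Suppose $\iota(x)$ is integral and $x\notin\nabla$. Subtract the components that lie in $\nabla$ and take a remaining component of minimal degree. The coefficients of its concatenations show that it pairs integrally with all tensors of divided power monomials. These span $\Delta$, so the component lies in $\nabla$, a contradiction.
\end{proof}

For a standard word $w=w_1\cdots w_{M+n}$ of weight $\nu$, put
\[
c_w=(w_1*\cdots*w_{M+n})^\circ/[w]!.
\]
Since $k^{*j}=[j]_k!\,k^j$, this is also the standard part of the $*$-product of the runs and stars of $w$. Let $\Rcal$ be the right ideal $\sum_k k*\Fcal$.

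\begin{lemma}\label{lemma:span}
Modulo $\Rcal^\circ$, the $\Lambda$-span of the $c_w$ equals $\varepsilon\,\iota(\Delta_\nu)$.
\end{lemma}
\begin{proof}
If $w$ does not begin with $\star_1$, then $c_w\in\Rcal^\circ$. Otherwise we use that by \eqref{eq:F}, $u*k$ is congruent modulo $\Rcal$ to a unit times $(q_k-q_k^{-1})F_ku$. Reading $w$ from the left, we find that $c_w$ is congruent to a unit times
\[
\varepsilon\,\iota\big(y_n(\cdots y_2(y_1v_1\otimes v_2)\cdots\otimes v_n)\big),
\]
where $y_i$ is the divided power monomial given by the letters that follow $\star_i$ up to the next star. These vectors span $\Delta_\nu$, because $N\otimes\Delta_i=\Ubold^-_\Lambda(N\otimes v_i)$ for every weight module $N$ over $\Ubold^-_\Lambda$.
\end{proof}

Let $\Ncal\subset\Fcal$ consist of the sums $\sum\varphi(F_{k_j}\cdots F_{k_1})\,k_1\cdots k_j$ with $\varphi$ in the graded $\Lambda$-dual of $\Ubold^-_\Lambda$. Let $\delta(w)=\sum w'\otimes w''$, the sum being over the factorizations $w=w'w''$ into nonempty words.

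\begin{lemma}\label{lemma:pbw}
We have $\delta\Ncal\subset\Ncal\otimes\Ncal$ and $\delta(\iota_i\nabla_i)\subset\iota_i\nabla_i\otimes\Ncal$. Under $*$, $\Ncal$ is a $\Lambda$-algebra generated by elements whose weights are negative roots.
\end{lemma}
\begin{proof}
The map $\delta$ is dual to the multiplication of $\Ubold^-_\Lambda$, respectively to its action on $\Delta_i$. The last assertion is the known description of the dual PBW basis. Lusztig's form identifies $\Ubold^-$ with $\Ncal\otimes\KK$, multiplicatively up to units \cite{lec}. The ordered products of divided powers of root vectors $F_\beta$ are an orthogonal basis of $\Ubold^-_\Lambda$ \cite[38.2, 41.1]{lus}. Their norms are products of factors $\prod_{t=1}^j(1-q_\beta^{-2t})^{-1}$, with $q_\beta=q^{(\beta,\beta)/2}$. So up to units the dual basis consists of the ordered monomials in the $(1-q_\beta^{-2})F_\beta$.
\end{proof}

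\section{Twisted cohomology with a variable exponent}\label{sect:exponent}

\subsection*{The topological description}
Fix distinct $z_1,\dots,z_n\in\CC$. Take variables $t_1,\dots,t_M$ and attach to $t_a$ a simple root $\beta_a$, so that $\alpha_k$ is used $m_k$ times. Let $U\subset\CC^M$ be the set where the $t_a$ and $z_i$ are all distinct, and put
\[
\Phi=\prod_{a,i}(t_a-z_i)^{(\beta_a,\lambda_i)}\prod_{a<a'}(t_a-t_{a'})^{-(\beta_a,\beta_{a'})}\prod_{i<j}(z_i-z_j)^{-(\lambda_i,\lambda_j)},\qquad \eta=d\log\Phi .
\]
The group $\Sigma=\prod_k\mathfrak S_{m_k}$ acts on $U$, and a suitable power $f=\Phi^e$, $e>0$, is a $\Sigma$-invariant regular function. Let $\LL$ and $\check\LL$ be the local systems of $\Lambda$-multiples of $\Phi^{-h}$ and $\Phi^h$, and put $\LL_b=\LL/s\LL$.

Let $Z_0$ be the compactification of $U$ by stable pointed curves used in \cite{loo}. Its boundary divisors are $D(Y)$, $D_i(Y)$ and $D_\infty(Y)$. Along them the $t_a$ with $a\in Y$ meet each other, $z_i$ and $\infty$ respectively. With $\beta=\sum_{a\in Y}\beta_a$, the residues of $\eta$ are
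\begin{equation}\label{eq:res}
(\rho,\beta)-\half(\beta,\beta),\qquad(\lambda_i+\rho,\beta)-\half(\beta,\beta),\qquad-(\nu+\rho,\beta)-\half(\beta,\beta).
\end{equation}
The first is positive if $\beta$ is a nonsimple root, since then $\rho(\check\beta)>1$. It is negative if $\beta=j\alpha_k$ with $j\ge2$. The second is positive if $\lambda_i-\beta$ is a weight of $\Vbold_i$, since then $\|\lambda_i-\beta+\rho\|<\|\lambda_i+\rho\|$. The third is always negative.

Choose a smooth projective $\Sigma$-equivariant compactification $Z$ of $U$ that dominates $Z_0$, has simple normal crossing boundary $D$, and on which $f$ is a morphism to $\mathbb P^1$. Let $a_E$ be the residue of $\eta$ along a component $E$ of $D$, and write $D=D^++D^0+D^-$ according to the sign of $a_E$.

For a $\Sigma$-invariant union $D'$ of components, extend a local system by zero across $D'$ and by the full direct image across the other components. The order of these operations does not matter. Let $H(D';\cdot)$ be the sign isotypical part of the $M$th cohomology of this extension. It is the cohomology of $U$ with supports whose closure avoids $D'$.

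Let $V$ be the tensor product of the simple $\glie$-modules with highest weights $\lambda_i$ and highest vectors $1_i$. Let $A$ be the space of linear forms on $V_\nu$ that vanish on $(\nlie_-V)_\nu$, so that $\dim A=\dim S_\KK$. Schechtman and Varchenko embed $A$ in the sign isotypical logarithmic forms by
\[
\omega_\psi=\sum\psi(f_{I_1}1_1\otimes\cdots\otimes f_{I_n}1_n)\,\zeta_{I_1}(z_1)\cdots\zeta_{I_n}(z_n)\,dt_1\wedge\cdots\wedge dt_M .
\]
The sum is over the ways of arranging $1,\dots,M$ in $n$ sequences. For $I=(a_j,\dots,a_1)$, $f_I$ is the corresponding product of Chevalley generators, and $\zeta_I(z)^{-1}=(t_{a_j}-t_{a_{j-1}})\cdots(t_{a_1}-z)$. We use the following result of \cite{loo,bbm,bfm}.

\begin{theorem}[Looijenga]\label{thm:loo}
The map $\psi\mapsto\omega_\psi$ identifies $A$ with
\[
\KZ_\kappa:=\im\big(H(D^++D^0;\LL_b)\to H(D^+;\LL_b)\big),
\]
and the KZ connection with the Gau\ss-Manin connection.
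\end{theorem}

The mixed Hodge structure on $\KZ_\kappa$ comes from the cyclic cover of $U$ on which $\Phi^b$ is single valued.

\begin{lemma}\label{lemma:poles}
For $\psi\in A$, the form $\omega_\psi$ has poles only along $D^+$. For small $h>0$ the integral
\[
G_h(\psi,\psi')=\int_U|\Phi|^{2h}\,\omega_\psi\wedge\overline{\omega_{\psi'}}
\]
converges absolutely.
\end{lemma}
\begin{proof}
The formula for $\omega_\psi$ makes sense with arbitrary elements of $\nlie_-$ attached to the variables and arbitrary vectors in place of the $1_i$. A residue along $t_a=t_{a'}$ replaces the two elements by their bracket. A residue along $t_a=z_i$ lets the element act on the $i$th vector. A residue along $t_a=\infty$ is zero, since $\psi$ kills $\nlie_-V$.

The residue along $D(Y)$, $D_i(Y)$ or $D_\infty(Y)$ is determined by the iterated residues that merge the points of $Y$ one at a time with a fixed one of them, with $z_i$, or with $\infty$ (see \cite[Corollary 1.2]{loo}). So it vanishes unless $\beta$ is a root in the first case, or $\lambda_i-\beta$ is a weight in the second. In the third case it always vanishes. By \eqref{eq:res}, $\Phi$ has positive order along each polar divisor of $\omega_\psi$ on $Z_0$. This gives the convergence. The convergence in turn excludes a pole along any $E\subset Z$ with $a_E\le0$.
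\end{proof}

\subsection*{Bundles on the line of exponents}
A \emph{wall} is a number $h$ such that $ha_E\in\ZZ$ for some $E$ with $a_E\ne0$. For $c>0$ not a wall, put $B_c=\sum_E\lfloor ca_E\rfloor E$. Let $\Pbold$ be the projective line with coordinate $h=v/u$. On $Z\times\Pbold$ consider the complex with terms
\[
\Omega^p_Z(\log D)(B_c)\boxtimes\Ocal_\Pbold(p-M)\qquad\text{and differential }u\,d+v\,\eta,
\]
and its subcomplex obtained by replacing $B_c$ with $B_c-D^0$. The inclusion induces a map $\phi_c:\Hcal'_c\to\Hcal_c$ between the sign parts of the $M$th direct images on $\Pbold$. Let $\Ecal_c$ be its image, with the filtration $F$ induced by the stupid filtration.

\begin{proposition}\label{prop:bundle}
\textup{(i)} All direct images of the two complexes are locally free, $\phi_c$ has constant rank, and $\Gr^p_F\Ecal_c$ is a sum of copies of $\Ocal(p-M)$.

\textup{(ii)} If $c<b=1/\kappa$ and $(c,b)$ contains no wall, then the fiber of $(\Ecal_c,F)$ at $b$ is $\KZ_\kappa$ with its Hodge filtration.

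\textup{(iii)} The bundles $\Ecal_c$ and $\Ecal_{c'}$ are canonically isomorphic away from the walls between $c$ and $c'$. For small $c$ we have $\Ecal_c=A\otimes\Ocal_\Pbold$.
\end{proposition}
\begin{proof}
Let $b$ be as in (ii). On $\Ocal(B_c)$ the connection $d+b\eta$ has residues $ba_E-\lfloor ca_E\rfloor$. These lie in $(0,1]$ along $D^+$ and in $[0,1)$ along the other components. Subtracting $D^0$ changes the residues there from $0$ to $1$. So at $h=b$ our complexes are the logarithmic complexes that compute $H(D^+;\LL_b)$ and $H(D^++D^0;\LL_b)$ with their Hodge filtrations. Their spectral sequences degenerate at $E_1$, by Deligne's theory on the cyclic cover \cite[\S\S2--3]{ev}. The map between the two groups is strict for $F$, being a morphism of mixed Hodge structures.

There are infinitely many such $b$. The spectral sequences over $\Pbold$ therefore degenerate generically. Their $E_1$-terms have the form (vector space)$\,\otimes\,\Ocal(p-M)$ and are torsion free, so they degenerate everywhere. Thus the direct images are locally free and commute with base change.

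The map $\Gr_F\phi_c$ is constant. At every point of $\Pbold$ the rank of $\phi_c$ is at least that of $\Gr_F\phi_c$, with equality exactly where $\phi_c$ is strict. Equality holds at infinitely many points, and hence everywhere by semicontinuity. This proves (i) and (ii).

Now define the complexes with any divisor $B=\sum n_EE$ in place of $B_c$. Consider the quotient of the complex for $B$ by that for $B-E$. Contraction with the logarithmic vector field normal to $E$ shows that multiplication by $va_E-un_E$ is null homotopic on it. If $a_E\neq0$, the inclusion is therefore a quasi-isomorphism away from $h=n_E/a_E$, in particular at $h=\infty$. Comparing $B_c$ and $B_{c'}$ with their maximum gives the first part of (iii).

For small $c$ we have $B_c=-D^-$. Lemma \ref{lemma:poles} then gives a map $A\otimes\Ocal_\Pbold\to F^M\Ecal_c$ that is injective on every fiber. By (ii) and Theorem \ref{thm:loo}, $\Ecal_c$ has rank $\dim A$.
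\end{proof}

\subsection*{Two lattices}
By (iii), the analytic stalk of $\Ecal_c$ at a point $b>0$ is a lattice in $A_\KK=A\otimes\KK$. For $c<b$ it is $L^+:=A\otimes\Lambda$. For $c>b$ it is a lattice $L^-$ that does not depend on $c$.

When $c>b$, an integral residue $ba_E-\lfloor ca_E\rfloor$ is positive along $D^-$ and nonpositive along $D^+$. When $c<b$ it is the other way round. The usual local computation of a logarithmic complex, which works with a holomorphic parameter, thus gives
\begin{equation}\label{eq:lattice}
L^\pm=\im\big(H(D^\pm+D^0;\LL)\to H(D^\pm;\LL)\big)=A_\KK\cap H(D^\pm;\LL).
\end{equation}
The second equality holds because $\phi_c$ has constant rank. Over $\KK$ the monodromy around every component of $D^\pm$ is nontrivial. So all of this takes place in $H^M(U;\LL\otimes\KK)$, and $A_\KK$ is the sign part of the image of $H^M_c(U;\LL\otimes\KK)$.

Complex conjugation (fixing $s$), followed by multiplication by $|\Phi|^{2h}$, carries $\LL$ to $\check\LL$. We denote the conjugates of $A_\KK$ and $L^\pm$ by $\check A_\KK$ and $\check L^\pm$. They satisfy \eqref{eq:lattice} with $\check\LL$ in place of $\LL$.

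\begin{lemma}\label{lemma:dual}
The intersection pairing $A_\KK\times\check A_\KK\to\KK$ makes $L^\pm$ and $\check L^\mp$ dual lattices. The form $G_h$ continues meromorphically to $\re h>0$, and
\[
L^-=\{a\in A_\KK: G_h(a,\psi)\in\Lambda\text{ for all }\psi\in A\}.
\]
\end{lemma}
\begin{proof}
All cohomology modules involved are free, so Poincar\'e duality is perfect over $\Lambda$. It makes the map that defines $L^\pm$ the transpose of the map that defines $\check L^\mp$. The cokernels are free, so the images are dual.

The intersection number of $\omega_\psi$ with the conjugate of $\omega_{\psi'}$ is holomorphic in $h$ off the walls and meromorphic at them. For small rational $h>0$, Lemma \ref{lemma:poles} shows that $\Phi^h\omega_\psi$ and $\Phi^h\omega_{\psi'}$ are holomorphic forms on a smooth projective model of the cyclic cover. The intersection number is then $G_h(\psi,\psi')$. So the two agree identically, and the last assertion restates that $L^-$ is dual to $\check L^+$.
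\end{proof}

\begin{proposition}\label{prop:weight}
For $j\in\ZZ$, $W_{M+j}\KZ_\kappa$ is the image of $L^+\cap s^{-j}L^-$ in $L^+/sL^+$.
\end{proposition}
\begin{proof}
We have $\LL=\LL_b\otimes f^*\mathbb X$, where $\mathbb X$ is the local system on $\CC^\times$ of $\Lambda$-multiples of $x^{-s/e}$. For a perverse sheaf $K$ on $\CC^\times$, extend $K\otimes\mathbb X$ to $\mathbb P^1$ by zero or by the full direct image at each of $0$ and $\infty$. Denote the cohomology by $T^!K$, $T^+K$, $T^-K$ or $T^*K$, according as we extend by zero at both points, only at $0$, only at $\infty$, or at neither.

Modulo $s$, $T^\pm K$ is the cohomology of a perverse sheaf on one affine line, and also the compactly supported cohomology of a perverse sheaf on another. By Artin vanishing it is concentrated in degree $0$ (this is Deligne's fiber functor \cite{katz}). Hence $T^\pm$ are exact functors to free $\Lambda$-modules. Let $K$ be the sign part of the image of
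\[
{}^p\Hcal^0(Rf_!\LL_b[M])\to{}^p\Hcal^0(Rf_*\LL_b[M]).
\]
Since $D^+=f^{-1}(0)$ and $D^-=f^{-1}(\infty)$, exactness and \eqref{eq:lattice} give $L^\pm=T^\pm K$.

By Saito's theory \cite{saito}, $K$ is pure of weight $M$ and semisimple, and the identification $\KZ_\kappa=T^+K/s$ respects mixed Hodge structures. We discard the constant summand of $K$, on which $T^\pm$ vanish. Then $H^\bullet_c(\CC^\times,K)$ and $H^\bullet(\CC^\times,K)$ are concentrated in degree $0$, so $L^!=T^!K$ and $L^*=T^*K$ are free as well.

Near $p\in\{0,\infty\}$ we have $K=\mathbb V[1]$ for a polarizable variation $\mathbb V$ of weight $M-1$. On a punctured disk at $p$, $\mathbb V\otimes\mathbb X$ has cohomology only in degree one. That cohomology $\Psi_p$ is the unipotent part of the nearby fiber of $\mathbb V$, with $s$ acting as a nonzero multiple of the logarithm $N_p$ of the monodromy. It follows that
\[
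L^+/L^!=\Psi_\infty,\qquad L^-/L^!=\Psi_0,\qquad L^*/L^!=\Psi_\infty\oplus\Psi_0 .
\]
In particular $L^!=L^+\cap L^-$ and $L^*=L^++L^-$. Reduction modulo $s$ yields the usual exact sequences of mixed Hodge structures
\begin{gather*}
H^0_c(\CC^\times,K)\to\KZ_\kappa\to\operatorname{Coker}(N_\infty)(-1)\to0,\\
0\to\operatorname{Ker}(N_0)\to\KZ_\kappa\to H^0(\CC^\times,K).
\end{gather*}
Here $H^0_c$ has weights $\le M$ and $H^0$ has weights $\ge M$. By Schmid's theorem \cite{schmid}, $\Psi_p$ carries the monodromy filtration centered at $M-1$. So a Jordan block of size $l$ contributes weight $M+l$ to the cokernel and weight $M-l$ to the kernel.

For $j\ge0$, the first sequence now shows that $W_{M+j}$ is the image of $\{a\in L^+:s^ja\in L^!\}=L^+\cap s^{-j}L^-$. In the second sequence, $\operatorname{Ker}(N_0)$ is $(L^*\cap s^{-1}L^+)/L^+$, and it maps to $L^+/sL^+$ by multiplication by $s$. For $l\ge1$, its part of weight $\le M-l$ is $\operatorname{Ker}(N_0)\cap\im(N_0^{l-1})$, which is represented by $s^{l-1}L^-\cap s^{-1}L^+$. So $W_{M-l}$ is the image of $s^lL^-\cap L^+$.
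\end{proof}

\section{Identification of the two filtrations}\label{sect:main}

\subsection*{The main theorems}
The weight filtration is flat, so it suffices to describe it at one base point.

\begin{theorem}\label{thm:weight}
Let $\kappa>0$ be rational and let $z_1<\cdots<z_n$ be real. The period pairing with the real cycles $\iota(x)$, $x\in S$, defined below gives an isomorphism
\[
\KZ_\kappa\cong\bar S^*=\Hom\big(\Delta(\nu),\nabla(\lambda_1)\otimes\cdots\otimes\nabla(\lambda_n)\big)^* .
\]
It takes the monodromy to the contragredient of the $R$-matrix action of the pure braid group, and
\[
W_{M-M_0+j}\,\KZ_\kappa=(J^{j+1})^\perp\qquad\text{for all }j\in\ZZ .
\]
\end{theorem}

\begin{theorem}\label{thm:hodge}
Let $\kappa>0$ be rational, let $z_1,\dots,z_n\in\CC$ be distinct and let $k\in\ZZ$. Then $F^{M-k}\KZ_\kappa\subset A$ is the set of values at $1/\kappa$ of the $A$-valued rational functions $a(h)$ such that
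\begin{enumerate}
\item[(i)] $a$ has no pole in $\CC$ outside the open interval $(0,1/\kappa)$,
\item[(ii)] for every $\psi\in A$, $G_h(a(h),\psi)$ has no pole in that interval,
\item[(iii)] $a(h)=O(h^k)$ as $h\to\infty$.
\end{enumerate}
\end{theorem}

The second theorem needs no further preparation.

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
Take $c$ slightly smaller than $1/\kappa$. Apply Proposition \ref{prop:bundle}(iii), and Lemma \ref{lemma:dual} at each point of the interval. They show that the functions in question are the global sections of $\Ecal_c(k\cdot\infty)$. By Proposition \ref{prop:bundle}(i), $F$ is the Harder-Narasimhan filtration of $\Ecal_c$. It splits, and $\Gr^p_F\Ecal_c(k)$ is a sum of copies of $\Ocal(p-M+k)$. The global sections therefore generate exactly $F^{M-k}\Ecal_c(k)$. Now use Proposition \ref{prop:bundle}(ii).
\end{proof}

\subsection*{Words as cycles}
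Let $X$ be a finite set whose elements are labeled by letters, each star being used at most once. On the configuration space $U_X\subset\CC^X$ we have the function
\[
\Phi_X=\prod_{\{x,y\}\subset X}(t_x-t_y)^{-(|x|,|y|)}
\]
and the local system $\check\LL_X$ of $\Lambda$-multiples of $\Phi_X^h$. We recover $U$, $\Phi$ and $\check\LL$ by using all the stars and fixing $t_{\star_i}=z_i$.

A word $w$ formed from the labels of $X$ defines a locally finite cycle. It is the union of the chambers of $U_X\cap\RR^X$ in which the labels, read from left to right, spell $w$. We orient it as an open subset of $\RR^X$ and give it the coefficient $|\Phi_X|^h$. It transforms by the sign character under permutations that preserve the labels.

Put the cycle of $u$ on a horizontal line above the cycle of $u'$, and sum over the possible divisions of $X$. For $x$ on the upper line and $y$ on the lower one, use the principal branch of $((t_x-t_y)/\ii)^{-h(|x|,|y|)}$. When the lines come together, its phase tends to $q^{\pm(|x|,|y|)/2}$, with the plus sign for $t_x>t_y$. Thus \emph{collapsing a stack of parallel lines onto the real axis is a homology between the stacked cycle and the $*$-product.}

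Now fix real $z_1<\cdots<z_n$. A combination $u$ of standard words of weight $\nu$ has a class $[u]$ in Borel-Moore homology, that is, in $H^M(U;\check\LL\otimes\KK)$. We have $[k*u']=[u'*k]=0$, because a top or bottom line without a star can be moved off to infinity. So $[\Rcal^\circ]=0$. By \eqref{eq:F} we also have $[\iota F_ky]=0$, so that $[\iota x]$ depends only on the orthogonal projection of $x$ to $S_\KK$. Lemma \ref{lemma:span} then gives
\begin{equation}\label{eq:span}
\sum_w\Lambda\,[c_w]=\varepsilon\,[\iota S^\#].
\end{equation}

\begin{lemma}\label{lemma:test}
We have $[c_w]\in\check L^+$. For $x\in S_\KK$, the intersection number of $[\iota x]$ with the conjugate of $[c_w]$ is a unit times the coefficient of $w$ in $\iota(x)$, divided by $[w]!$.
\end{lemma}
\begin{proof}
Choose a real point for each run of $w$, so that these points and the $z_i$ appear in the order prescribed by $w$. Draw parallel lines of positive slope through all of them. Put each run on its own line, keeping the stars at the $z_i$. Letting the slope tend to zero shows that this cycle represents $[c_w]$.

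Instead, turn the lines upright and bend their ends so that all asymptotic directions are different. The closure of the cycle in $Z_0$ then meets only divisors $D_\infty(Y)$, and divisors $D(Y)$ with $Y$ inside one run. Their residues \eqref{eq:res} are negative. So the closure in $Z$ avoids $D^++D^0$, and $[c_w]\in\check L^+$.

In the same way, $[w]!\,[c_w]$ is represented by a cycle with one vertical line for each ordinary letter. This cycle is closed in $\CC^M$. The cycle $\iota(x)$ is bounded, since its words begin and end with a star. Over $\KK$ every $D_\infty(Y)$ has nontrivial monodromy, so the supports at infinity are immaterial, and we may count intersection points. These are transversal and form one $\Sigma$-orbit in the chambers of $w$. Each contributes the same unit times the coefficient of $w$.
\end{proof}

The remaining ingredient is proved in the appendix.

\begin{proposition}\label{prop:admissible}
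For $x\in S$, the class $[\iota x]$ lies in $H(D^-;\check\LL)$.
\end{proposition}

\subsection*{Proof of Theorem \ref{thm:weight}}
By \eqref{eq:span} and Lemma \ref{lemma:test}, $x\mapsto[\iota x]$ maps $S_\KK$ to $\check A_\KK$. It is injective by Lemmas \ref{lemma:test} and \ref{lemma:integral}, and the dimensions agree. We use it to identify the two spaces. Proposition \ref{prop:admissible} and \eqref{eq:lattice} give $S\subset\check L^-$.

Let $C\subset L^+$ be the $\Lambda$-span of the conjugates of the $[c_w]$. By Lemmas \ref{lemma:test} and \ref{lemma:integral}, the vectors that pair integrally with $C$ are exactly those of $S$. Since $\check L^-$ is dual to $L^+\supset C$, it is contained in $S$. Hence $\check L^-=S$ and $C=L^+$. Conjugating the second equality and using \eqref{eq:span}, we obtain
\[
\check L^-=S,\qquad \check L^+=\varepsilon\,S^\#.
\]
The first identity and Lemma \ref{lemma:dual} give $\KZ_\kappa=L^+/sL^+\cong\bar S^*$.

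Choose an orthogonal basis $(e_\gamma)$ of $S$ over the discrete valuation ring $\Lambda$, and let $j_\gamma$ be the order of $\langle e_\gamma,e_\gamma\rangle$. Then $J^j$ is spanned by the $e_\gamma$ with $j_\gamma\ge j$, and $\check L^+$ has the basis $(s^{M_0-j_\gamma}e_\gamma)$. In terms of the dual basis, $L^+$ is spanned by the $e_\gamma^*$ and $L^-$ by the $s^{j_\gamma-M_0}e^*_\gamma$. By Proposition \ref{prop:weight}, $W_{M-M_0+j}$ is spanned by the $e^*_\gamma$ with $j_\gamma\le j$. This is $(J^{j+1})^\perp$.

It remains to compute the monodromy. Placing $\iota_ix_i$ on the horizontal line through $z_i$ gives a flat family of cycles over the convex set $\im z_1>\cdots>\im z_n$. Its limit at a real configuration is the part of $\iota_1x_1*\cdots*\iota_nx_n$ in which the stars have the order of that configuration. So it suffices to treat two adjacent factors, say the first two, and to prove
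\[
(\iota_1*\iota_2)(y)_{21}=(\iota_2*\iota_1)(\check Ry)_{21}\qquad(y\in\Vbold_1\otimes\Vbold_2).
\]
Here the subscript retains the words in which $\star_2$ precedes $\star_1$, and $\check R$ is the braiding with $\check R(x\otimes v_2)=q^{(|x|,\lambda_2)}v_2\otimes x$. For $y=x\otimes v_2$, both sides equal $q^{(|x|,\lambda_2)/2}$ times the concatenation of $\star_2$ and $\iota_1x$. Both sides commute with the $F_k$, and such $y$ generate $\Vbold_1\otimes\Vbold_2$ under the $F_k$. \qed

\section{Tilting modules and the WZW system}\label{sect:appl}

Let $Q$ be a tilting module, lifted to $\Lambda$. Andersen \cite{and1} filters $\Hom(\Delta(\nu),Q)$ by the order of vanishing of the composition pairing with $\Hom(Q,\nabla(\nu))$.

\begin{corollary}\label{cor:andersen}
If all $\Delta(\lambda_i)$ are simple at $h=1/\kappa$, then the weight filtration of $\KZ_\kappa$ is dual to the Andersen filtration of $\bar S$, shifted by $M-M_0$. If moreover no $q_k^2$ equals $1$ there, then $M_0=0$, $L^-\subset L^+$, and all weights are at least $M$.
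\end{corollary}
\begin{proof}
Here $Q=\Delta=\nabla$ is tilting and its form is unimodular. Transposition identifies $\Hom(Q,\nabla(\nu))$ with $S$, and the composition pairing with $\langle\ ,\ \rangle$. So $J$ is the Andersen filtration and $S\subset S^\#$. Apply Theorem \ref{thm:weight} and the description of $L^\pm$ in its proof.
\end{proof}

Let $g^*$ be the dual Coxeter number, and suppose that $\lambda_1,\dots,\lambda_n,\nu$ have level at most $\ell$, where $\ell\ge1$. Let $\Wcal_\ell\subset A$ be the space of conformal blocks of level $\ell$ at $(z_1,\dots,z_n,\infty)$. We have $\Wcal_\ell\subset\Wcal_{\ell+1}$. For $\kappa=\ell+g^*$ we use two known facts. First, $\Wcal_\ell$ is a pure Hodge substructure of weight $M$ of $\KZ_\kappa$ (\cite{ram,bel}, and \cite{bfm} for general $\nu$). Second, its dimension is the multiplicity of $\Delta(\nu)$ as a direct summand of $\bigotimes_i\Delta(\lambda_i)$, since both numbers are given by the Kac-Walton formula \cite{tel,ap}. The following was conjectured in \cite[\S1.6]{bfm}.

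\begin{corollary}\label{cor:wzw}
For $\kappa=\ell+g^*$ we have $W_{M-1}\KZ_\kappa=0$ and $W_M\KZ_\kappa=\Wcal_\ell$. Moreover
\[
F^{M-k}\KZ_\kappa\subset\Wcal_{\ell+k+1}\qquad\text{for all }k\ge0 .
\]
\end{corollary}
\begin{proof}
Let $0<b'\le1/\kappa$ be rational. Then $0<b'(\lambda_i+\rho,\alpha)<1$ for every positive root $\alpha$, and likewise for $\nu$. So at $h=b'$ these weights lie in the lowest alcove, and their Weyl modules are simple by the linkage principle \cite{and2}. No $q_k^2$ equals $1$ at $b'$. Thus Corollary \ref{cor:andersen} applies at every such $b'$.

For $b'=1/\kappa$ it shows that $W_{M-1}=0$ and that $\dim W_M$ is the rank of the composition pairing. Since $\Delta(\nu)=\nabla(\nu)$ is simple, this rank is its multiplicity as a direct summand. The two facts above now give $W_M=\Wcal_\ell$.

Let $a(h)$ be as in Theorem \ref{thm:hodge}. At each wall in $(0,1/\kappa)$ its germ lies in $L^-\subset L^+$. So $a$ is a polynomial of degree at most $k$. At $h_j=1/(\kappa+j)$, $j\ge1$, its germ lies in $L^+\cap L^-$. Proposition \ref{prop:weight} and the first part, applied at level $\ell+j$, give $a(h_j)\in\Wcal_{\ell+j}$. The image of $a$ in $A/\Wcal_{\ell+k+1}$ therefore vanishes at the $k+1$ points $h_1,\dots,h_{k+1}$. So it is identically zero.
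\end{proof}

Let $d\in\{1,2,3\}$ be the ratio of the square lengths of long and short roots.

\begin{corollary}\label{cor:zero}
If $1/\kappa$ is a positive multiple of $d$, then $\KZ_\kappa$ is pure of type $(0,0)$ for all dominant $\lambda_1,\dots,\lambda_n,\nu$.
\end{corollary}
\begin{proof}
All $q_k$ specialize to $\pm1$, so $M_0=M$. The finite dimensional modules are semisimple, with the Weyl modules as simple objects \cite[33.2]{lus}. The form on $S$ is therefore unimodular, and Theorem \ref{thm:weight} gives weight zero. A Hodge structure of weight zero that occurs in the cohomology of a pair of varieties has type $(0,0)$.
\end{proof}

When $d>1$, it is not enough that $1/\kappa$ be an integer. Take $\kappa=1$ and $n=2$, let $\lambda_1=\lambda_2$ be the fundamental weight of a short simple root $\alpha_k$, and let $\nu=2\lambda_1-\alpha_k$. Then $M=1$, $M_0=0$, and $S$ is generated by a vector whose norm is a unit times $[2]_k$. The weight is $2$ if $d=2$ and $1$ if $d=3$.

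\section{Appendix: integrality of real cycles}

We prove Proposition \ref{prop:admissible}. Let $X$ be a labeled set as in Section \ref{sect:main}, with $m$ elements. The stars are now allowed to move. The Fulton-MacPherson blowup of $\CC^X$ has a boundary divisor for each $Y\subset X$ with at least two elements, and $\Phi_X$ has order $a_Y=-\sum_{\{x,y\}\subset Y}(|x|,|y|)$ along it. Extend $\check\LL_X$ by zero where $a_Y<0$ and by the full direct image elsewhere. Let $\Jcal_X$ be the derived direct image of this extension on $\CC^X$. The construction shows the following.
\begin{enumerate}
\item[(a)] $\Jcal_X$ is translation invariant and constructible for the stratification by diagonals. Where the points of $X'\subset X$ are distinct from those of $X''=X-X'$, a branch of the mixed factors of $\Phi^h_X$ identifies it with $\Jcal_{X'}\boxtimes\Jcal_{X''}$.
\item[(b)] If $a_X>0$, then $\Jcal_X$ is the full direct image of its restriction to the complement of the smallest diagonal.
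\item[(c)] $\Jcal_X\otimes\KK$ is the full direct image of $\check\LL_X\otimes\KK$.
\end{enumerate}

\begin{lemma}\label{lemma:purity}
The local cohomology sheaves $\Hcal^j_{\RR^X}(\Jcal_X)$ vanish for $j<m$, and $\Gcal_X:=\Hcal^m_{\RR^X}(\Jcal_X)$ is torsion free over $\Lambda$.
\end{lemma}
\begin{proof}
The stalks are finitely generated. By the long exact sequence for multiplication by $s$ and Nakayama's lemma, it suffices to prove the vanishing for the reduction $\bar\Jcal$ of $\Jcal_X$ modulo $s$.

That reduction is the direct image of the logarithmic complex with differential $d-b\,d\log\Phi_X$. So it is unchanged by further blowups of the boundary \cite[\S2]{bbm}. We may thus assume that a single valued positive power $f_X$ of $\Phi_X$ is a morphism to $\mathbb P^1$. The extension by zero then takes place exactly along $f_X^{-1}(\infty)$. Hence
\[
\bar\Jcal=R\mathrm{pr}_!\,Rg_*(\check\LL_X/s),\qquad U_X\xrightarrow{\,g=(\mathrm{id},f_X)\,}\CC^X\times\CC\xrightarrow{\ \mathrm{pr}\ }\CC^X .
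\]
As $g$ is an immersion and $\mathrm{pr}$ is affine, both functors are left exact for the perverse $t$-structure \cite{bbd}. So the local cohomology of $\bar\Jcal$ along a stratum of complex dimension $l$ lies in degrees $\ge m-l$. The real points have real codimension $l$ in that stratum, so the local cohomology along them lies in degrees $\ge m$. These real strata partition $\RR^X$.
\end{proof}

By the lemma and (c), $\Gcal_X$ is a subsheaf of the sheaf of $\KK$-linear combinations of real chambers. Its sections over an open set are the $m$th cohomology of $\Jcal_X$ there with supports in $\RR^X$. Call a combination of words \emph{admissible} if its cycle is a section of $\Gcal_X$. This is a local condition on $\RR^X$, and it is preserved by $\Lambda$-linear combinations. Single letters are admissible.

\begin{lemma}\label{lemma:rules}
\textup{(i)} If $u$ and $u'$ are admissible and share no star, then $u*u'$ is admissible.

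\textup{(ii)} If $a_X>0$ and $\delta(u)$ is a sum of tensors of admissible elements, then $u$ is admissible.
\end{lemma}
\begin{proof}
(i) For each division $X=X'\sqcup X''$, property (a) gives an exterior product class in the $m$th cohomology of $\Jcal_X$ with supports in $(\RR+\ii)^{X'}\times\RR^{X''}$. This set lies in the tube $T=\{\max_x|\im t_x|\le1\}$. The strata are invariant under dilation, so restriction from $\CC^X-\RR^X$ to $\CC^X-T$ is an isomorphism on the cohomology of $\Jcal_X$. Hence so is
\[
H^m_{\RR^X}(\CC^X,\Jcal_X)\to H^m_T(\CC^X,\Jcal_X).
\]
The sum of our classes thus defines a section of $\Gcal_X$. Over $\KK$, the group on the right is the Borel-Moore homology of $T\cap U_X$. In it the stacked cycle is homologous to $u*u'$. So the section is $u*u'$.

(ii) Consider the open sets on which $\re t_x<\re t_y$ for all $x\in X'$ and $y\in X''$, for the divisions of $X$ into two nonempty parts. They cover the real points off the smallest diagonal. On each of them the cycle of $u$ is the exterior product cycle given by a component of $\delta(u)$. By (a) it is a section of $\Gcal_X$ there. By (b) this section extends across the smallest diagonal.
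\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:admissible}]
We first show by induction on word length that all elements of $\Ncal$ are admissible. By Lemmas \ref{lemma:pbw} and \ref{lemma:rules}(i), we need only consider an element of weight $-\beta$, with $\beta$ a nonsimple positive root. Then $a_X$ is the first number in \eqref{eq:res} and is positive. So Lemma \ref{lemma:rules}(ii) applies.

A second induction shows that all elements of $\iota_i\nabla_i$ are admissible. Indeed, for a nonzero element of weight $\lambda_i-\beta$ with $\beta\ne0$, $a_X$ is the second number in \eqref{eq:res} and is positive. So Lemmas \ref{lemma:pbw} and \ref{lemma:rules}(ii) apply again. By Lemma \ref{lemma:rules}(i), $(\iota_1*\cdots*\iota_n)(x)$ is then admissible for every $x\in\nabla_\nu$.

Let $\Jcal$ be the restriction of $\Jcal_X$ to the slice $\CC^M$ on which $t_{\star_i}=z_i$ for all $i$. At a real point of the slice, the stars belong to different clusters of coinciding points. Translating these clusters identifies $(\CC^X,\RR^X,\Jcal_X)$ locally with the product of $(\CC^M,\RR^M,\Jcal)$ and $(\CC^n,\RR^n,\Lambda)$. So $\Hcal^j_{\RR^M}(\Jcal)$ vanishes for $j<M$, and the cycle $\iota(x)$ is a section of $\Hcal^M_{\RR^M}(\Jcal)$.

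If $x\in S$, this section has compact support, so $[\iota x]$ comes from $H^M_c(\CC^M,\Jcal)$. Every $D_\infty(Y)$ has negative residue. Hence this group is the cohomology of $\check\LL$ with supports whose closure in $Z_0$ avoids the divisors of negative residue. The divisor $D^-$ maps into their union. It follows that $[\iota x]\in H(D^-;\check\LL)$.
\end{proof}

\end{document}
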